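\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\tr}{{\mathrm{tr}}}
\renewcommand{\O}{O_{\prec}}
\renewcommand{\u}{\mathbf{u}}
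\renewcommand{\v}{\mathbf{v}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Tracy--Widom limits for random product states]
{Tracy--Widom limits for random product states and for samples without
concentration of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the largest eigenvalues of a sum of $n$ independent rank-one
projections in dimension $N\asymp n$, drawn from an isotropic law with
light-tailed marginals. The existing general theory of edge universality for
dependent coordinates requires quadratic forms of a sample to concentrate at the
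Gaussian rate. We prove the Tracy--Widom law and an optimal local law as soon as
the variance of these forms improves on the Cauchy--Schwarz bound by a constant
factor, and we show that this condition cannot be omitted. In particular, a
mixture of random product states in $(\C^d)^{\otimes k}$ has GUE statistics at
its upper edge whenever $d\to\infty$, with no restriction on $k$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns sample covariance matrices whose observations have strongly
dependent coordinates. A basic instance comes from quantum information. Prepare
each of $k$ particles with $d$ levels in an independent, uniformly random pure
state, and repeat the experiment $n$ times. The resulting product states and
their unnormalized mixture are
\begin{equation}\label{eq:product}
\x_j=\v_{j,1}\otimes\cdots\otimes\v_{j,k}\in\C^N,\qquad
H=\sum_{j=1}^n\x_j\x_j^*,\qquad N=d^k.
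\end{equation}

Ambainis, Harrow, and Hastings \cite{AHH} used this model to investigate how much
of random matrix theory survives without independent entries or unitary
invariance. For fixed $k$ and $n/N\to\phi$, they showed that the spectrum follows
the Marcenko--Pastur law and that the largest eigenvalue tends to
$(1+\sqrt\phi)^2$. Real versions are known as row products or Khatri--Rao
products \cite{Rud,Ver}. Later work has treated linear statistics \cite{Lyt},
growing orders and symmetric tensors \cite{BVZ,CYY,Yua,CM}, and first-order
limits of extreme eigenvalues \cite{KNH}. The literature known to us determines
neither the scale nor the law of the fluctuations of the largest eigenvalue of
(\ref{eq:product}) for any $k\geq2$.

For independent coordinates, these fluctuations follow the Tracy--Widom law
\cite{Joh00,Joh01,PY}. The general theory for dependent coordinates rests on the
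hypothesis that, for each deterministic matrix $A$, with high probability
\begin{equation}\label{eq:QFC}
|\x^*A\x-N^{-1}\Tr A|\leq N^{-1+\eps}\|A\|_\HS.
\end{equation}
(We state it for isotropic vectors of length about one.) Under this hypothesis,
Fan, Ma, Paquette, and Wang \cite{FMPW} proved the averaged local law, Ma and
Misiakiewicz \cite{MM} proved the anisotropic local law, and Chen and Lyu
\cite{CL} proved the Tracy--Widom law, following work of Bao and Xu \cite{BX} on
log-concave vectors. Product states present two difficulties for this theory:\\

\noindent{\bf Fluctuating quadratic forms.} If $A$ is traceless and acts on one
particle, the variance of $\x^*A\x$ is about $d^{k-1}$ times larger than
(\ref{eq:QFC}) permits.\\

\noindent{\bf Non-Gaussian directions.} For every product unit vector $\u$, the
moment $N^2\E|\u^*\x|^4$ equals $(2d/(d+1))^k$, whereas the Gaussian value is 2.
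A comparison with a Gaussian model must show that the edge eigenvectors avoid all
such directions.\\

We show that (\ref{eq:QFC}) is not needed. For any isotropic unit vector, the
Cauchy--Schwarz inequality bounds the variance of $\x^*A\x$ by
$N^{-1}\|A\|_\HS^2$. Hypothesis (\ref{eq:QFC}) asks to improve this by a factor
$N^{-1+2\eps}$. Apart from a tail bound on one-dimensional marginals, we ask only
for a factor $1-\delta$. Section \ref{sec:model} interprets this as the spectral
gap of a Markov chain.

In Section \ref{sec:results}, we state the Tracy--Widom limit and the local law,
and we give an example in which the limit fails when the gap closes. In Section
\ref{sec:tensor}, we verify our assumptions for (\ref{eq:product}) whenever
$d\to\infty$, with $k$ fixed or growing at any rate. We treat the upper edge,
identity covariance, and samples of fixed length. Hypothesis (\ref{eq:QFC}) allows
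the length to vary slightly, so our results do not contain those of
\cite{FMPW,MM,CL}. They also leave open the case of bounded $d$.

The proofs occupy Section \ref{sec:proofs} and Appendix \ref{sec:resolvent}. They
start from an idea of Fan, Johnstone, and Sun \cite{FJS}. In their study of
outliers in random effects models, a Schur complement exposes a quadratic form in
a resolvent $G$. Its mean and variance are then identified through deterministic
approximations for \emph{arbitrary} linear and quadratic functions $\Tr GV$ and
$\Tr GVGV'$ \cite[Lemmas 6.1--6.2]{FJS}. There the vectors are Gaussian and the
spectral argument is far from the spectrum. We use this pair of approximations as
a substitute for (\ref{eq:QFC}), so that $\x^*G\x$ concentrates because of the
randomness in $G$. This requires them to hold on the local scale and for matrices
$V,V'$ that depend on $G$. We achieve both by regarding the two kinds of
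functions as integral operators over the law of $\x$ and approximating them in
operator norm.

Several further ingredients are borrowed. We add one sample at a time while moving
the spectral argument, as in \cite{MP}, in the barrier method of \cite{BSS,CT},
and in the method of characteristics of \cite{HL,vSW,AH}. Our closed equation for
quadratic functions parallels those for band matrices in \cite{EKYYa,DY,YY}. The
final step combines the relaxation theorem of Landon and Yau \cite{LY} with a
Green function comparison \cite{EYY,PY}. As in \cite{XYYY}, this comparison runs
for a short time and relies on quantum unique ergodicity of eigenvectors.

\subsection*{Notational conventions}
$\|\cdot\|$, $\|\cdot\|_\HS$, and $\|\cdot\|_\tr$ are the operator,
Hilbert--Schmidt, and trace norms, and $\|\cdot\|_q$ is the $L^q$ norm of a
function. For an $N\times N$ matrix $A$, we set $\av A=N^{-1}\Tr A$,
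$A_{\u\v}=\u^*A\v$, $\Im A=(A-A^*)/2i$, and
\[|A|_\infty=N^{-1}\|A\|,\qquad |A|_2=N^{-1}\|A\|_\HS,\qquad
|A|_1=N^{-1}\|A\|_\tr.\]
Scalars also denote multiples of the identity $I$. Eigenvalues are listed as
$\lambda_1\geq\lambda_2\geq\ldots$.

An event has high probability if its probability exceeds $1-N^{-D}$ for every
fixed $D$ and all large $N$. We write $\xi\prec\zeta$ or $\xi=\O(\zeta)$ if
$|\xi|\leq N^\eps\zeta$ with high probability for every fixed $\eps>0$, uniformly
in deterministic parameters. All resolvents below have polynomially bounded norm.
Hence such bounds pass to conditional expectations and, by a net argument, hold
simultaneously over spectral arguments.

\section{Model}\label{sec:model}

Let $\F=\R$ and $\beta=1$, or $\F=\C$ and $\beta=2$. Let $\x_1,\ldots,\x_n$ be
independent copies of a vector $\x\in\F^N$ with law $\nu$, and set
\[H=\sum_{j=1}^n\x_j\x_j^*,\qquad \phi=n/N.\]

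\begin{assumption}\label{assump:main}
As $N\to\infty$, the following hold for a constant $\delta>0$.
\begin{enumerate}[(a)]
\item (Sample size) $\delta\leq\phi\leq1/\delta$.
\item (Isotropy) $\|\x\|=1$ and $\E\x\x^*=I/N$.
\item (Marginals) $\u^*\x\prec N^{-1/2}$, uniformly over deterministic unit
vectors $\u$.
\item (Spectral gap) For all $A\in\F^{N\times N}$,
\[\E|\x^*A\x-\av A|^2\leq(1-\delta)N^{-1}\|A\|_\HS^2.\]
If $\F=\C$, the same bound holds for $\E|\x^\top A\x|^2$.
\end{enumerate}
\end{assumption}

With $\delta=0$, part (d) follows from (b). The extra condition for $\F=\C$
excludes, for example, real vectors multiplied by a random phase.

We identify a kernel with its integral operator on $L^2(\nu)$. Let $\Pi$ be the
projection onto constants, and define
\[P(\y,\y')=N|\y^*\y'|^2,\qquad P_0=P-\Pi,\qquad Q(\y,\y')=N(\y^*\y')^2.\]

\begin{proposition}\label{prop:gap}
Under Assumption \ref{assump:main}(b), $P$ is a reversible Markov operator, and
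$P_0$ and $Q$ are positive semi-definite. Part (d) says that
$\|P_0\|\leq1-\delta$ and, if $\F=\C$, that $\|Q\|\leq1-\delta$.
\end{proposition}
\begin{proof}
Isotropy gives $P1=1$. The kernels $P_0$ and $Q$ are the Gram kernels of
$\sqrt N(\y\y^*-I/N)$ and $\sqrt N\,\y\y^\top$. A Gram kernel has the same
non-zero spectrum as the corresponding second moment operator.
\end{proof}

Let $\mu_0$ be the Marcenko--Pastur law, whose Stieltjes transform
$m_0:\C^+\to\C^+$ solves
\begin{equation}\label{eq:MP}
z=-\frac1{m_0(z)}+\frac{\phi}{1+m_0(z)}.
\end{equation}
Its upper edge and the associated scale are
\[E_+=(1+\sqrt\phi)^2,\qquad \sigma=(1+\sqrt\phi)^{4/3}\phi^{-1/6}.\]
The density vanishes like a square root at $E_+$. Hence, for bounded
$\kappa\geq0$ and $\eta>0$, with $\kappa$ small in the first estimate,
\begin{equation}\label{eq:sqrt}
\Im m_0(E_+-\kappa+i\eta)\asymp\sqrt{\kappa+\eta},\qquad
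\Im m_0(E_++\kappa+i\eta)\asymp\frac{\eta}{\sqrt{\kappa+\eta}}.
\end{equation}

Throughout, $W$ is an independent GOE ($\beta=1$) or GUE ($\beta=2$) matrix whose
off-diagonal entries have variance $1/N$. We denote by $\mathrm{TW}_{\beta,p}$
the limit law of $(N^{2/3}(\lambda_j(W)-2))_{j\leq p}$.

\section{Extreme eigenvalues}\label{sec:results}

Our main result is the following.

\begin{theorem}[Edge universality]\label{thm:TW}
Under Assumption \ref{assump:main}, for every fixed $p\geq1$,
\[\Big(\sigma^{-1}N^{2/3}(\lambda_j(H)-E_+)\Big)_{j\leq p}
\to\mathrm{TW}_{\beta,p}\quad\text{in law.}\]
\end{theorem}

Its proof uses a local law with the same error terms as for Gaussian samples.

\begin{theorem}[Local law and spectral norm]\label{thm:local}
Suppose Assumption \ref{assump:main} holds, and fix $\eps>0$.
\begin{enumerate}[(a)]
\item Let $G=(H-z)^{-1}$, where $z=E+i\eta\in\C^+$ satisfies
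$\eps\leq|z|\leq1/\eps$ and $N\eta\Im m_0(z)\geq N^\eps$. Then for deterministic
unit vectors $\u,\v$,
\[\av G-m_0(z)\prec\frac1{N\eta},\qquad
\u^*(G-m_0(z))\v\prec\sqrt{\frac{\Im m_0(z)}{N\eta}}.\]
\item With high probability, $\lambda_1(H)\leq E_++N^{-2/3+\eps}$.
\end{enumerate}
\end{theorem}

The next example shows that quadratic forms need not concentrate at all, and that
Assumption \ref{assump:main}(d) cannot be dropped.

\begin{example}
Let $\v_1,\v_2$ be uniform on the unit sphere of $\F^{N/2}$ and let $\chi$ be a
uniform sign, all independent. For fixed $\vartheta\in(0,1]$, set
\[\x=\Big(\sqrt{(1+\vartheta\chi)/2}\;\v_1,\;
\sqrt{(1-\vartheta\chi)/2}\;\v_2\Big),\qquad A_0=\diag(I,-I).\]
Parts (b) and (c) hold. As $\x^*A_0\x=\vartheta\chi$, even the weak concentration
condition of \cite{BZ} fails. Given $\chi$, the form $\x^*A\x$ has mean
$\av A+\vartheta\chi\av{AA_0}$ and variance $O(N^{-2}\|A\|_\HS^2)$. So
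$\|P_0\|=\vartheta^2+O(1/N)$, and $\|Q\|=O(1/N)$ if $\F=\C$. Thus Theorem
\ref{thm:TW} applies for every $\vartheta<1$.

For $\vartheta=1$, the matrix $H$ splits into two blocks containing
$n_1\sim\mathrm{Binomial}(n,1/2)$ and $n_2=n-n_1$ samples. Applying Theorem
\ref{thm:TW} to each block, $\lambda_1(H)$ is within $O_\P(N^{-2/3})$ of
$(1+\sqrt{2\max(n_1,n_2)/N})^2$, which fluctuates on the larger scale $N^{-1/2}$.
\end{example}

\section{Tensor product models}\label{sec:tensor}

Unlike (\ref{eq:QFC}), our assumptions are stable under tensor products.

\begin{proposition}\label{prop:tensor}
Let $\x=\v_1\otimes\cdots\otimes\v_k$, where the $\v_s\in\F^{d_s}$ are
independent and satisfy Assumption \ref{assump:main}(b,d) with a common $\delta$.
Suppose $\|\u^*\v_s\|_q\leq C_qd_s^{-1/2}\|\u\|$ for all $s$, $\u$, and $q\geq2$.
If $N=d_1\cdots d_k$ and $k=o(\log N)$, then $\x$ satisfies Assumption
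\ref{assump:main}(b--d).
\end{proposition}
\begin{proof}
Part (b) is clear. For (c), write $\u^*\x=\sum_i\v_1(i)\xi_i$, where each $\xi_i$
is a linear form in $\v_2\otimes\cdots\otimes\v_k$. Conditioning and Minkowski's
inequality give $\|\u^*\x\|_q^2\leq C_q^2d_1^{-1}\sum_i\|\xi_i\|_q^2$. By
induction $\|\u^*\x\|_q\leq C_q^kN^{-1/2}\|\u\|$, and $C_q^k=N^{o(1)}$. For (d),
the kernels $P$ and $Q$ are the tensor products of those of the factors, so their
eigenvalues multiply. Now apply Proposition \ref{prop:gap}.
\end{proof}

\begin{corollary}[Random product states]
In the model (\ref{eq:product}), let $d\to\infty$, let $k=k(d)\geq1$ be
arbitrary, and let $n\asymp d^k$. Then Theorems \ref{thm:TW} and \ref{thm:local}
hold with $\beta=2$. They hold with $\beta=1$ if the factors are instead uniform
on the real unit sphere or on $\{\pm d^{-1/2}\}^d$.
\end{corollary}
\begin{proof}
We have $k/\log N=1/\log d\to0$, and the factors have sub-Gaussian marginals.
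Their fourth moments give $\|P_0\|=1/(d+1)$ and $\|Q\|=2/(d+1)$ on the complex
sphere, $\|P_0\|=2/(d+2)$ on the real sphere, and $\|P_0\|=2/d$ on the cube.
\end{proof}

\section{Proofs}\label{sec:proofs}

Section \ref{subsec:first} proves Theorem \ref{thm:local}. Section
\ref{subsec:variance} shows that quadratic forms in the resolvent have the
Gaussian covariance near $E_+$, and Section \ref{subsec:TW} deduces Theorem
\ref{thm:TW}. Assumption \ref{assump:main} is in force throughout, and $\y,\y'$
denote further independent samples from $\nu$.

For matrices $A,B$ and a function $h$, define
\[\KK[A,B](\y,\y')=A_{\y\y'}B_{\y'\y},\qquad
\LL[A,B](\y,\y')=A_{\y\y'}B_{\y\y'},\qquad V_h=N\,\E_\y[h(\y)\y\y^*].\]
Then $P=N\KK[I,I]$, $Q=N\LL[I,I]$, and
$\int f\,\KK[A,B]h\,d\nu=N^{-2}\Tr V_fAV_hB$. Thus $\KK[I,G]$ and $\KK[G,G]$
encode linear and quadratic functions of a resolvent $G$. The following
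inequalities are deterministic, so they may be applied to random $A,B,h$.

\begin{lemma}[Kernel bounds]\label{lemma:kernel}
For fixed $q$, uniformly in $A,B,h$,
\[\|A_{\y\y}\|_q\prec|A|_1,\qquad\|A_{\y\y'}\|_q\prec|A|_2,\qquad
\|V_h\|\prec\|h\|_2.\]
Each $M\in\{\KK[A,B],\KK[B,A],\LL[A,B]\}$, and its transpose, satisfies
\[\|M\|_\HS\prec|A|_2|B|_2,\qquad\|M\|_\tr\prec|A|_1|B|_1,\qquad
\|M\|\prec|A|_\infty|B|_1.\]
\end{lemma}
\begin{proof}
Assumption \ref{assump:main}(b,c) gives $\|\u^*\y\|_q\prec N^{-1/2}\|\u\|$. The
first bound follows from the singular value decomposition. Applied to $A^*A$, it
controls the moments of $\|A\y'\|$, and conditioning on $\y'$ gives the second.
H\"older's inequality gives the bounds on $V_h$ and $\|M\|_\HS$.

For the last two bounds, it suffices to treat rank-one matrices wherever
$|\cdot|_1$ appears. If $A$ and $B$ have rank one, then so does $M$, and
$\|M\|_\tr=\|M\|_\HS$. Now let $A$ be arbitrary and $B=\u\v^*$ with unit vectors
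$\u,\v$. By isotropy, the kernel $A_{\y\y'}$ has operator norm $|A|_\infty$. We
obtain $M$ by multiplying this kernel or its transpose by a linear form on each
side. These forms are at most $N^{-1/2+\eps}$ outside a set of measure $2N^{-D}$,
and that set contributes at most $C\|A\|N^{-D/2}$ in Hilbert--Schmidt norm.
\end{proof}

We will need resolvent estimates in the presence of a small Gaussian component.
For $m\in\C^+$, set $b=(1+m)^{-1}$ and
\[H_{l,t}=\sqrt t\,W+\sum_{j\leq l}\x_j\x_j^*,\qquad
z_{l,t}(m)=-\frac1m-tm+\frac lNb,\qquad
s_{l,t}(m)=1-t|m|^2-\frac lN|mb|^2.\]
Direct computation gives
\begin{equation}\label{eq:char}
\Im z_{l,t}(m)=\frac{s_{l,t}(m)\Im m}{|m|^2},\qquad
z_{l,t}'(m)=\frac1{m^2}-t-\frac lNb^2,\qquad
|z_{l,t}'(m)|\geq\frac{s_{l,t}(m)}{|m|^2}.
\end{equation}
The next two lemmas are proved in Appendix \ref{sec:resolvent}.

\begin{lemma}\label{lemma:linear}
Fix $K,\eps>0$. Let $0\leq t\leq N^{-1/4}$, $0\leq l\leq n$, and $m\in\C^+$ with
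$|m|,|1+m|\in[1/K,K]$. Suppose $s=s_{l,t}(m)>0$ and
\[\Psi=(Ns)^{-1/2}\leq N^{-\eps}\Im m.\]
Then $G=(H_{l,t}-z_{l,t}(m))^{-1}$ satisfies, for deterministic unit vectors
$\u,\v$,
\[(G-m)_{\u\v}\prec\Psi,\qquad \av G-m\prec\frac{\Psi^2}{\Im m},\qquad
N\|\KK[I,G-m]\|+N\|\LL[I,G-m]\|\prec\Psi.\]
\end{lemma}

\begin{lemma}\label{lemma:FA}
If moreover $t=0$, then $\av G-m\prec\Psi^2/s$.
\end{lemma}

By the Ward identity $G^*G=GG^*=\Im G/\Im z$, Lemma \ref{lemma:linear} also gives
\begin{equation}\label{eq:ward}
|G|_2\prec\Psi,\qquad\|G\u\|=\|G^*\u\|\prec N^{1/2}\Psi.
\end{equation}

\subsection{First-order behavior}\label{subsec:first}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $\eps\leq|z|\leq1/\eps$, equation (\ref{eq:MP}) forces
$|m_0|\asymp|1+m_0|\asymp1$. Part (a) is Lemma \ref{lemma:linear} with $l=n$,
$t=0$, and $m=m_0(z)$, since $s\asymp\eta/\Im m$ by (\ref{eq:char}).

For (b), let $E=E_++\kappa$ with $N^{-2/3+\eps}\leq\kappa\leq4$, and take
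$\eta=N^{-1/3}\sqrt\kappa\leq N^{-\eps/2}\kappa$. At $E+i\eta$ and $E+2i\eta$, we
have $\Im m_0\asymp N^{-1/3}$ and $s\asymp\sqrt\kappa$ by (\ref{eq:sqrt}). So
Lemma \ref{lemma:FA} applies at both points, with error $1/(N\kappa)$. Consider
the positive function
\[g(\lambda)=\Im\Big(\frac2{\lambda-E-i\eta}-\frac1{\lambda-E-2i\eta}\Big)
=\frac{6\eta^3}{((\lambda-E)^2+\eta^2)((\lambda-E)^2+4\eta^2)}.\]
As $\int g\,d\mu_0\leq C\eta^3\kappa^{-5/2}$, we obtain
\[\eta\Tr g(H)\prec N\eta^4\kappa^{-5/2}+\eta/\kappa\leq2N^{-\eps/2}.\]
An eigenvalue within distance $\eta$ of $E$ would contribute at least $3/5$. So
with high probability $H$ has no eigenvalue in $[E_++N^{-2/3+\eps},E_++4]$.

It remains to exclude eigenvalues above $u=E_++3$. For each $l\leq n$, the
Marcenko--Pastur law with parameter $l/N$ is supported in $[0,E_+]$. The same
argument with $\kappa\asymp1$ shows that, with high probability, no $H_{l,0}$ has
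an eigenvalue in $[u-1,u+1]$. Then Lemma \ref{lemma:linear} at $u+iN^{-1/3}$,
where $|m|\leq1/3$, gives with high probability
\[\frac{\det(H_{l+1,0}-u)}{\det(H_{l,0}-u)}
=1+\x_{l+1}^*(H_{l,0}-u)^{-1}\x_{l+1}>0\qquad\text{for all }l<n.\]
By interlacing, at most one eigenvalue crosses $u$ at each step, and the sign
shows that none does. Since $H_{0,0}=0$, this proves (b).
\end{proof}

\subsection{Covariance of quadratic forms at the edge}\label{subsec:variance}

\noindent{\bf Notation:} For the rest of Section \ref{sec:proofs}, we fix
\[m=m_0(E_+)=-\frac1{1+\sqrt\phi},\qquad b=\frac1{1+m}>0,\qquad\psi=N^{-1/3},\]
so that
\begin{equation}\label{eq:critical}
E_+-\phi b=-1/m,\qquad\phi m^2b^2=1,\qquad z_{n,0}''(m)=2\sigma^3.
\end{equation}
Let $a>0$ be a small constant and $r=\lfloor N^{2/3+a}\rfloor$. We write
$\xi\lesssim\zeta$ or $\xi=O_a(\zeta)$ if $\xi\prec N^{Ca}\zeta$ for an absolute
constant $C$.

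Call $X=H_{l,t}+\alpha$ \emph{admissible} if $n-r-O(1)\leq l\leq n$, $t\geq0$,
and
\[t=(n-l)b^2/N+O(1/N),\qquad\alpha=tm+(n-l)b/N+O(1/N).\]
Deleting one sample preserves admissibility. Write $R(z)=(X-z)^{-1}$.

The function $\hat z=z_{l,t}+\alpha$ has $\hat z(m)=E_++O(1/N)$,
$\hat z'(m)=O(1/N)$, and $\hat z''(m)=2\sigma^3+o(1)$. So for
$N^{-1/3+a}\leq\rho\leq c$, the point $z_\rho=\hat z(m+(1+i)\rho)$ satisfies
$|z_\rho-E_+|\asymp\Im z_\rho\asymp\rho^2$. Lemma \ref{lemma:linear} applies to
$R(z_\rho)$ with $\Psi\asymp(N\rho)^{-1/2}$. Let $R_1,R_2$ be these resolvents at
$\rho_1=N^{-1/3+a}$ and $\rho_2=N^{-3/10}$.

Consider the window
\[\cW=\{z\in\C:|z-E_+|\leq N^{-2/3+2a},\ |\Im z|\geq N^{-2/3-8a}\},\]
and let $G=R(z)$ with $z\in\cW$. For real $\lambda$, we have
$|\lambda-z_{\rho_1}|\leq CN^{10a}|\lambda-z|$, so (\ref{eq:ward}) transfers from
$R_1$ to $G$. The identity $G-R_1=(z-z_{\rho_1})GR_1$ then bounds $|G-R_1|_1$ and
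$(G-R_1)_{\u\u}$ by $O_a(\psi)$. With Lemmas \ref{lemma:kernel} and
\ref{lemma:linear}, this shows that each of
\begin{equation}\label{eq:window}
|G|_2,\quad|\Im G|_1,\quad N^{-1/2}\|G\u\|,\quad G_{\u\u}-m,\quad\av G-m,\quad
N\|\KK[I,G-m]\|,\quad N\|\LL[I,G-m]\|
\end{equation}
is $O_a(\psi)$, for any unit vector $\u$ independent of $X$. Furthermore,
\begin{equation}\label{eq:R2}
|R_2|_2\prec N^{-1/60}\psi,\qquad|G-R_2|_1\lesssim N^{1/20}\psi,\qquad
|R_2|_1\prec1.
\end{equation}
The first bound is (\ref{eq:ward}), and the second follows from
$|G-R_2|_1\leq C\rho_2^2N|G|_2|R_2|_2$. For the third, use
$|\lambda-z_{\rho_2}|^{-1}\leq C+C\sum_\rho\Im(\lambda-z_\rho)^{-1}$, with the
sum over dyadic $\rho\in[\rho_2,c]$.

Set $\Lambda(w)=\Im\Tr\log(X-w)$. An \emph{observable} is a function
\[\Phi=\Phi(X)=F(\Lambda(w_0),\ldots,\Lambda(w_p)),\]
where $F$ is fixed, smooth, and bounded with bounded derivatives, and each disc
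$|w-w_i|\leq\Im w_i/2$ lies in $\cW\cap\C^+$.

In this subsection, $\x=\x_l$, and a tilde marks quantities defined with
$\tilde X=X-\x\x^*$. Then
\begin{equation}\label{eq:SM}
G=\tG-\frac{\tG\x\x^*\tG}{1+\tG_{\x\x}},\qquad
\x^*G=\frac{\x^*\tG}{1+\tG_{\x\x}},\qquad
\Lambda(w)-\tilde\Lambda(w)=\arg(1+\tilde R(w)_{\x\x}).
\end{equation}
The factor $(1+\tG_{\x\x})^{-1}=1-G_{\x\x}$ is polynomially bounded, and
(\ref{eq:window}) gives
\begin{equation}\label{eq:tilde}
|G-\tG|_1\lesssim\psi^2,\qquad\Phi-\tilde\Phi\lesssim\psi,\qquad
h(\x):=\frac{\Phi}{1+\tG_{\x\x}}=b\tilde\Phi+O_a(\psi).
\end{equation}
Both of the following lemmas start from the identity
\begin{equation}\label{eq:SD}
(z-\alpha)G=-I+\sqrt t\,WG+\sum_{j\leq l}\x_j\x_j^*G,
\end{equation}
in which $z-\alpha=E_++O_a(\psi)$ and $l/N=\phi+O_a(\psi)$.

\begin{lemma}[Ergodicity]\label{lemma:QUE}
Let $X$ be admissible, $\Phi$ an observable, and $G=R(z)$, $S=R(w)$ with
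$z,w\in\cW$. Then $\E[\Phi\Tr P_0\KK[G,S]]\lesssim N^{-1/6}\psi^2$. If $\F=\C$,
the same bound holds for $\E[\Phi\Tr Q\LL[G,S]]$.
\end{lemma}
\begin{proof}
Let $M=P_0(1-P_0)^{-1}$. By the spectral gap and Lemma \ref{lemma:kernel},
$\|M\|_\HS\leq\delta^{-1}\|P\|_\HS\prec1$. Apply
$A\mapsto\E[\Phi\Tr M\KK[A,S]]$ to (\ref{eq:SD}). As $|I|_2=N^{-1/2}$ and
$|\sqrt t\,WG|_2\lesssim N^{-1/6}\psi$, the first two terms on the right
contribute $O_a(N^{-1/6}\psi^2)$. By exchangeability and (\ref{eq:SM}), the sum
contributes
\[\frac lN\,\E\Tr M\KK[V_h\tG,\tS]
-l\,\E\Tr\Big(M\,\KK[I,\tS]\,\frac{h}{1+\tS_{\x\x}}\,\KK[\tG,\tS]\Big).\]
Here we have integrated over $\x$, and the fraction acts by multiplication in the
variable $\x$.

By (\ref{eq:window}), (\ref{eq:tilde}), and Lemma \ref{lemma:kernel}, we have
$V_h=b\tilde\Phi+O_a(\psi)$ and $N\KK[I,\tS]=mP+O_a(\psi)$ in operator norm. The
fraction is $b^2\tilde\Phi+O_a(\psi)$ in $L^4$, and the kernel $\KK[\tG,\tS]$ is
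$O_a(\psi^2)$ in $L^4$. Making these replacements and removing the tildes
therefore costs $O_a(\psi^3)$. We arrive at
\[\E\big[\Phi\Tr M(E_+-\phi b+\phi b^2mP)\KK[G,S]\big]\lesssim N^{-1/6}\psi^2.\]
By (\ref{eq:critical}) the middle factor is $-(1-P)/m$, and $M(1-P)=P_0$. For the
second claim, replace $\KK$, $P$, and $M$ by $\LL$, $Q$, and $Q(1-Q)^{-1}$.
\end{proof}

Write $Z_A(\y)=A_{\y\y}-\av A$ for a centered quadratic form.

\begin{lemma}[Gaussian covariance]\label{lemma:cov}
In the setting of Lemma \ref{lemma:QUE}, let $J=\Im S$. Then
\[\E[\Phi\,Z_G(\y)Z_J(\y)]=\frac2{\beta N^2}\E[\Phi\Tr GJ]
+O_a(N^{-1/60}\psi^2).\]
\end{lemma}
\begin{proof}
We may assume $\Im w>0$. We first show that
\begin{equation}\label{eq:PZ}
\E\|PZ_J\|_2\lesssim N^{-1/30}\psi.
\end{equation}
Write $J=\sum_i\theta_i\u_i\u_i^*$ in an eigenbasis of $X$, and set
$f_{ij}(\y)=(\y^*\u_i)(\u_j^*\y)$. Then $PZ_J=\sum_i\theta_iP_0f_{ii}$, and
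\[\sum_i\theta_i^2\|P_0f_{ii}\|_2^2\leq
\sum_{i,j}\theta_i\theta_j\|P_0^{1/2}f_{ij}\|_2^2=\Tr P_0\KK[J,J].\]
The right side has expectation $O_a(N^{-1/6}\psi^2)$ by Lemma \ref{lemma:QUE} and
bilinearity. At most $C\rho_2^4N^2|R_2|_2^2\prec N^{1/10}$ eigenvalues lie within
$\rho_2^2$ of $E_+$. By Cauchy--Schwarz, they contribute
$O_a(N^{1/20-1/12}\psi)$ to (\ref{eq:PZ}). As $\|f_{ii}\|_2\prec1/N$, the other
eigenvalues contribute $\O(N|R_2|_2^2\Im w)=O_a(N^{-1/30}\psi)$. This proves
(\ref{eq:PZ}).

By (\ref{eq:SM}), $Z_J(\y)=Z_{\tilde J}(\y)+\bar g-g(\y)$, where
\[g(\y)=\Im\frac{\tS_{\y\x}\tS_{\x\y}}{1+\tS_{\x\x}},\qquad\bar g=\E_\y g(\y).\]
Take the $(\y,\y)$ entry of (\ref{eq:SD}), multiply by $\Phi Z_J(\y)$, and use
$\E_\y Z_J=0$. This gives
\[(z-\alpha)\E[\Phi Z_GZ_J]=\mathrm I+\mathrm{II}+\mathrm{III}-\mathrm{IV},\]
where
\begin{align*}
\mathrm I&=\sqrt t\,\E[\Phi(WG)_{\y\y}Z_J(\y)],&
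\mathrm{II}&=l\,\E[h\,I_{\y\x}\tG_{\x\y}Z_{\tilde J}(\y)],\\
\mathrm{III}&=l\,\E[h\,I_{\y\x}\tG_{\x\y}\,\bar g],&
\mathrm{IV}&=l\,\E[h\,I_{\y\x}\tG_{\x\y}\,g(\y)].
\end{align*}

For $\mathrm I$, integrate by parts in $W$. The derivative of $G$ gives
\[-t\,\E\big[\Phi\big(\av GZ_G(\y)+(2/\beta-1)N^{-1}(G^2)_{\y\y}\big)Z_J(\y)\big]
\lesssim t\psi^2.\]
The derivative of $\Phi Z_J$ gives terms $tN^{-1}(BG)_{\y\y}$ with coefficients
$\O(1)$, where $B$ is $S\y\y^*S$, $N^{-1}S^2$, $R(w_i)$, or the adjoint of one of
these. Each is $O_a(t\psi^2)$ by (\ref{eq:window}). So $\mathrm I\lesssim\psi^3$.

For $\mathrm{II}$, split $h=b\tilde\Phi+h_1$. In the first part, use
$N\E_\x[I_{\y\x}\tG_{\x\y}]=\tG_{\y\y}$. In the second, $\|h_1\|_2\lesssim\psi$,
and the kernel $NI_{\y\x}\tG_{\x\y}$ is $mP+O_a(\psi)$ in operator norm. By
(\ref{eq:PZ}) for $\tilde X$ and (\ref{eq:tilde}),
\[\mathrm{II}=\phi b\,\E[\Phi Z_GZ_J]+O_a(N^{-1/30}\psi^2).\]
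For $\mathrm{III}$, we have
$N\E_\y[I_{\y\x}\tG_{\x\y}]=\tG_{\x\x}=m+O_a(\psi)$ and
$\bar g=bN^{-1}\Im(\tS^2)_{\x\x}+O_a(\psi^3)$. Hence
\[\mathrm{III}=\phi b^2mN^{-2}\,\E[\Phi\Tr J(S+S^*)]+O_a(\psi^3).\]

For $\mathrm{IV}$, note that $I_{\y\x}\prec N^{-1/2}$, while resolvent entries
between $\x$ and $\y$ are $O_a(\psi)$. So replacing $h$ by $b\tilde\Phi$ and
$(1+\tS_{\x\x})^{-1}$ by $b$ costs $O_a(N^{1/2}\psi^4)=O_a(N^{-1/6}\psi^2)$. The
remaining matrices are independent of $\x$ and $\y$, and we omit their tildes.
Since $\Im(S_{\y\x}S_{\x\y})=S_{\x\y}J_{\y\x}+(S^*)_{\y\x}J_{\x\y}$, up to this
error $\mathrm{IV}=\phi b^2\E[\Phi(T_1+T_2)]$, where
\[T_1=N\E_{\x,\y}[I_{\y\x}G_{\x\y}S_{\x\y}J_{\y\x}],\qquad
T_2=N\E_{\x,\y}[I_{\y\x}G_{\x\y}(S^*)_{\y\x}J_{\x\y}].\]
Regard either expression as a bilinear function $T(A,B)$ of its two middle
factors, so that $A=G$ and $B\in\{S,S^*\}$. Then
\[T(A,B)=T(A,B-R_2)+T(A-R_2,R_2)+T(R_2,R_2).\]

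In the first term, pair $NI_{\y\x}$ with the entry of $A-m$. This kernel has
operator norm $O_a(\psi)$ by (\ref{eq:window}). The entries of $B-R_2$ and $J$
form a kernel of trace norm $O_a(N^{1/20}\psi^2)$, by (\ref{eq:R2}) and Lemma
\ref{lemma:kernel}. So we may replace $A$ by $m$ at cost $O_a(N^{1/20}\psi^3)$.
In the same way, Lemma \ref{lemma:linear} lets us replace the second argument of
the other two terms by $m+(1+i)\rho_2$. The cost is at most
$\O(N^{-1/60}\psi)\,(|A-R_2|_1+|R_2|_1)\,|J|_1\lesssim N^{-1/60}\psi^2$. Finally,
$T(A',I)$ and $T(I,A')$ are $\O(|A'|_2|J|_2)$ for any matrix $A'$. By
(\ref{eq:R2}),
\[T(A,B)=mT(I,B)+mT(A,I)+O_a(N^{-1/60}\psi^2).\]
Up to this error, therefore,
\[T_1+T_2=m\Tr P\big(\KK[J,S]+\KK[S^*,J]+\KK[J,G]\big)+m\Tr Q\LL[G,J].\]
Now $\Tr\Pi\KK[A,B]=N^{-2}\Tr AB$, and in the real case
$Q\LL[G,J]=P\KK[G,J]$. Lemma \ref{lemma:QUE} and (\ref{eq:tilde}) yield
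\[\mathrm{IV}=\phi b^2mN^{-2}\,
\E\big[\Phi\big(\Tr J(S+S^*)+(2/\beta)\Tr GJ\big)\big]+O_a(N^{-1/60}\psi^2).\]
The first trace cancels against $\mathrm{III}$, and (\ref{eq:critical}) gives the
lemma.
\end{proof}

\subsection{Fluctuations of the largest eigenvalues}\label{subsec:TW}

Define
\[X(l,t)=H_{l,t}+tm+(n-l)b/N,\qquad t_l=(n-l)b^2/N,\qquad
\widehat H=X(n-r,t_{n-r}).\]
Thus $H=X(n,0)$, and $\widehat H$ has $r$ samples replaced by a Gaussian matrix.

\begin{lemma}\label{lemma:compare}
For any observable, $\E\Phi(H)-\E\Phi(\widehat H)\lesssim N^{-1/60}$.
\end{lemma}
\begin{proof}
Write $\mu(w)=\av{R(w)}-m$ and $J_i=\Im R(w_i)$. Denoting partial derivatives of
$F$ by subscripts, set
\[\mathcal A(X)=-\frac12\sum_iF_i\Im\Big[\mu(w_i)^2
+\frac{2/\beta-1}{N^2}\Tr R(w_i)^2\Big]
+\frac1{\beta N^2}\sum_{i,j}F_{ij}\Tr J_iJ_j.\]
Fix $n-r\leq l<n$ and let $X=X(l,t_{l+1})$. We claim that both
$\E\Phi(X(l+1,t_{l+1}))$ and $\E\Phi(X(l,t_l))$ equal
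\begin{equation}\label{eq:step}
\E\Phi(X)+b^2\E\mathcal A(X)+O_a(N^{-1/60}\psi^2).
\end{equation}
Summing over $l$ then proves the lemma, as $r\psi^2\leq N^a$.

The first matrix is $X+\x\x^*-b/N$, with $\x=\x_{l+1}$ independent of $X$. Write
$R=R(w)$ and $\mu=\mu(w)$. By Taylor expansion and (\ref{eq:window}), the change
in $\Lambda(w)$ is
\begin{align*}
&\Lambda(w+b/N)-\Lambda(w)+\Im\log\big(1+R(w+b/N)_{\x\x}\big)\\
&\qquad=\Im\Big[bZ_R(\x)+\frac{b^2}N(R^2)_{\x\x}-\frac{b^2}{2N^2}\Tr R^2
-\frac{b^2}2(\mu+Z_R(\x))^2\Big]+O_a(\psi^3).
\end{align*}
This equals $bZ_{\Im R}(\x)+O_a(\psi^2)$. Its mean over $\x$ is
$(b^2/2)\Im[N^{-2}\Tr R^2-\mu^2-\E_\x Z_R^2]+O_a(\psi^3)$, where
$\Im Z_R^2=(Z_R+Z_{R^*})Z_{\Im R}$. Expand $F$ to second order, and apply Lemma
\ref{lemma:cov} with the observables $F_i$ and $F_{ij}$. This gives
(\ref{eq:step}).

For the second matrix, realize $\sqrt t\,W$ as a matrix Brownian motion $W_t$.
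It\^o's formula gives
\[d\Tr\log(X(l,t)-w)=\Tr R\,dW_t
+\frac N2\Big[m^2-\mu^2-\frac{2/\beta-1}{N^2}\Tr R^2\Big]dt.\]
The covariation of $\Lambda(w_i)$ and $\Lambda(w_j)$ is
$2(\beta N)^{-1}\Tr J_iJ_j\,dt$, so
$\partial_t\E\Phi(X(l,t))=N\E\mathcal A(X(l,t))$. The interval $[t_{l+1},t_l]$
has length $b^2/N$. On this interval, the display and (\ref{eq:window}) show that
$\Tr\log(X(l,t)-w)$ changes by $O_a(\psi)$ plus a real number not depending on
$w$. By Cauchy's estimates, $\mu$ changes by $O_a(\psi^2)$, and the divided
differences $N^{-2}\Tr R(w)R(w')=(\mu(w)-\mu(w'))/(N(w-w'))$ change by
$O_a(\psi^3)$. So $\mathcal A$ changes by $O_a(\psi^3)$, and integration gives
(\ref{eq:step}).
\end{proof}

We apply the following result to $\widehat H$. It is \cite[Theorem 2.2]{LY},
translated, rescaled, and reflected to the upper edge; see also \cite{AH} for
general $\beta$.

\begin{theorem}[Landon--Yau]\label{thm:LY}
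Let $U\in\F^{N\times N}$ be deterministic and Hermitian with $\|U\|\leq N^C$, and
set $m_U(z)=\av{(U-z)^{-1}}$. Let $\eta_*=N^{-\gamma}$ for a fixed
$\gamma\in(0,2/3]$. Suppose that for some $E_U\in\R$ we have
$\lambda_1(U)\leq E_U+\eta_*$ and, for $0\leq\kappa\leq c$ and $\eta\leq10$,
\begin{align*}
\Im m_U(E_U-\kappa+i\eta)&\asymp\sqrt{\kappa+\eta}
&&\text{if }\eta\geq\eta_*+\sqrt{\eta_*\kappa},\\
\Im m_U(E_U+\kappa+i\eta)&\asymp\eta/\sqrt{\kappa+\eta}
&&\text{if }\eta\geq\eta_*.
\end{align*}
Let $N^\eps\sqrt{\eta_*}\leq t\leq N^{-\eps}$, let $\xi>\lambda_1(U)$ solve
$tm_U'(\xi)=1$, and set $E_t=\xi-tm_U(\xi)$ and $\sigma_t^3=-t^3m_U''(\xi)/2$.
Then $(\sigma_t^{-1}N^{2/3}(\lambda_j(U+\sqrt t\,W)-E_t))_{j\leq p}
\to\mathrm{TW}_{\beta,p}$ in law.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:TW}]
Fix $a$ small enough that the error in Lemma \ref{lemma:compare} tends to zero.
We first prove the theorem for $\widehat H$. Take $U=H_{n-r,0}$,
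$t=t_{n-r}\asymp N^{-1/3+a}$, and $\eta_*=N^{-2/3+a}$. Let $\check m$ and $E_U$
be the Stieltjes transform and upper edge of the Marcenko--Pastur law with
parameter $(n-r)/N$. By Theorem \ref{thm:local} and (\ref{eq:sqrt}), the
hypotheses of Theorem \ref{thm:LY} hold with high probability. For the second
estimate when $\eta<\kappa/2$, we use that no eigenvalue lies within $\kappa/2$
of $E_U+\kappa$, so that
$\Im m_U(E_U+\kappa+i\eta)\asymp(\eta/\kappa)\Im m_U(E_U+\kappa+i\kappa)$.

To identify $E_t$ and $\sigma_t$, let $\xi_0=z_{n-r,0}(m)$. As $\check m$ inverts
$z_{n-r,0}$ and $z_{n-r,0}'(m)=t$, we have
\[\xi_0-E_U\asymp t^2,\qquad\check m(\xi_0)=m,\qquad t\check m'(\xi_0)=1,\qquad
-t^3\check m''(\xi_0)/2=\sigma^3+o(1).\]
With high probability, $f=m_U-\check m$ is analytic and bounded by $N$ on a disc
$|z-\xi_0|\leq ct^2$. For any $\eps\in(0,a)$, Theorem \ref{thm:local}(a) gives
$f\prec N^\eps/(Nt^2)$ on its boundary, apart from the arcs where
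$|\Im z|<N^{-\eps}t^2$. These have relative length $O(N^{-\eps})$. As $\log|f|$
is subharmonic, $f\prec1/(Nt^2)$ on the disc of half the radius. By Cauchy's
estimates, $m_U'$ and $m_U''$ agree with $\check m'$ and $\check m''$ near
$\xi_0$ to relative error $\O(N^{-3a})$. Hence $\xi-\xi_0\prec N^{-3a}t^2$ and
$\sigma_t=\sigma+o(1)$. Since $E_t$ is the minimum of the convex function
$z-tm_U(z)$ over $z>\lambda_1(U)$,
\[E_t+tm+rb/N=\xi_0+rb/N+\O(1/(Nt))=E_++\O(N^{-2/3-a}).\]
Applying Theorem \ref{thm:LY} conditionally on $U$ proves the claim for
$\widehat H$.

To pass to $H$, fix $u_1,\ldots,u_p\in\R$ and set $E_j=E_++\sigma u_jN^{-2/3}$.
Let $E_0=E_++2N^{-2/3+a}$, $\ell=N^{-2/3-a}$, $\eta=N^{-2/3-7a}$, and
$w_j=E_j+i\eta$. For $X\in\{H,\widehat H\}$, define
\[\mathcal N_j=\frac{\Lambda(w_j)-\Lambda(w_0)}\pi
=\sum_i\frac1\pi\int_{E_j}^{E_0}\frac{\eta\,dE}{(\lambda_i(X)-E)^2+\eta^2}.\]
Each summand lies in $[0,1]$. If $\lambda_i$ is at distance $d_i\geq\ell$ from
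$\{E_j,E_0\}$, the summand differs from $\mathbf 1\{E_j\leq\lambda_i\leq E_0\}$
by at most $\eta(E_0-E_j)/d_i^2$. As $d_i\geq cN^{-3a}|\lambda_i-z_{\rho_1}|$,
these errors sum to at most $C\eta N^{-2/3+7a}N^2|R_1|_2^2\prec N^{-a}$. With
probability tending to one, $\lambda_1(X)\leq E_0-\ell$ for both matrices, and so
\[\#\{i:\lambda_i>E_j+\ell\}-1/3\leq\mathcal N_j\leq
\#\{i:\lambda_i>E_j-\ell\}+1/3.\]
Take a smooth $\theta:\R\to[0,1]$ equal to 1 on $(-\infty,1/3]$ and to 0 on
$[2/3,\infty)$. On the same event, the observable
$\Phi=\prod_{j=1}^p\theta(\mathcal N_j-j+1)$ satisfies
\[\mathbf 1\{\lambda_j\leq E_j-\ell\text{ for all }j\leq p\}\leq\Phi\leq
\mathbf 1\{\lambda_j\leq E_j+\ell\text{ for all }j\leq p\}.\]
As $\ell=o(N^{-2/3})$, Lemma \ref{lemma:compare} transfers the limit law from
$\widehat H$ to $H$.
\end{proof}

\appendix

\section{Resolvent approximations}\label{sec:resolvent}

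This appendix establishes Lemmas \ref{lemma:linear} and \ref{lemma:FA}. As
samples are added, the function $\y\mapsto G_{\y\y}-m$ evolves by a martingale
increment and a drift driven by $\KK[G,G]$. This operator has norm of order
$\Psi^2$, which is too large for a direct Gronwall argument. We show that it
solves an approximate Riccati equation, and that the spectral gap keeps it small
on functions of mean zero.

\subsection{Preliminaries}

\begin{lemma}\label{lemma:azuma}
Let $D_0,\ldots,D_{j-1}$ be random matrices, with $D_l$ measurable for
$\mathcal F_{l+1}$ in a filtration $(\mathcal F_l)$. Suppose that $j$, the
dimensions, and $\|D_l\|$ are at most $N^C$, and that $\|D_l\|\prec a_l$ for
deterministic $a_l\geq N^{-C}$. Then
\[\Big\|\sum_{l<j}\big(D_l-\E[D_l\mid\mathcal F_l]\big)\Big\|
\prec\Big(\sum_{l<j}a_l^2\Big)^{1/2}.\]
\end{lemma}
\begin{proof}
Truncate $D_l$ at norm $N^\eps a_l$, and apply the matrix Azuma inequality
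\cite[Theorem 7.1]{Tro} to the Hermitian dilations of the centered terms.
\end{proof}

The operators $\KK[A,B]$ and $\LL[A,B]$ live on the space of polynomials of
degree at most two in $\y,\bar\y$. This has dimension $O(N^2)$, so the lemma
applies to them and to quadratic forms.

Denote by $L$ and $m_\circ$ the values of $l$ and $m$ in Lemma
\ref{lemma:linear}. We omit the subscript $t$, and for $0\leq l\leq L$ we set
\[\rho=\Im m_\circ,\qquad\Psi_l=(Ns_l(m_\circ))^{-1/2},\qquad
\omega_l=\Psi_l^2/\rho.\]
As $Ns_l$ decreases by an amount of order one at each step,
\begin{equation}\label{eq:sums}
c\Psi_l^2\leq\omega_l\leq N^{-\eps}\Psi_l,\qquad
\sum_{l\leq j}\Psi_l^2\leq C\log N,\qquad
\sum_{l\leq j}\Psi_l^q\leq C_q\Psi_j^{q-2}\quad(q>2).
\end{equation}
Let $\DD_l$ be the closed disc about $m_\circ$ of radius
$r_l=c\min(\rho,s_l(m_\circ))$. These discs decrease with $l$. For small $c$, on
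the disc of radius $2r_l$ we have $\Im m\asymp\rho$ and
$s_l(m)\asymp s_l(m_\circ)$, and also
\begin{equation}\label{eq:zprime}
|z_l'(m)|\geq c\max(\rho,s_l(m_\circ)).
\end{equation}
By (\ref{eq:char}), only the lower bound $c\rho$ needs proof. Put
$w=\sqrt{l/N}\,mb$, so that $m^2z_l'=1-tm^2-w^2$. If this has modulus at most
$1/2$, then $|\Re w|\geq1/2$ and $l\geq cN$. Since
$\Im w=\sqrt{l/N}\,|b|^2\Im m$, we get
$|\Im(tm^2+w^2)|\geq c\rho-Ct\rho$, as required.

For $m\in\DD_l$, define
\[G_l=(H_l-z_l(m))^{-1},\qquad Y_l(\y)=(G_l)_{\y\y}-m,\qquad
\cK_l=\KK[G_l,G_l].\]
Write $\bar Y_l=\E_\y Y_l=\av{G_l}-m$, $Y_l^\circ=Y_l-\bar Y_l$, and
$\cK_l^\circ=(1-\Pi)\cK_l(1-\Pi)$. The deterministic approximation of
$\cK_l^\circ$ is
\[\Theta_l=\frac{m^2}NP_0\Big(1-\frac lNm^2b^2P_0\Big)^{-1}.\]
As $(l/N)|mb|^2<1$, the spectral gap gives
\begin{equation}\label{eq:Theta}
\|\Theta_l\|\leq C/N,\qquad
\Theta_{l+1}-\Theta_l=b^2\Theta_l\Theta_{l+1}=b^2\Theta_l^2+O(N^{-3}).
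\end{equation}

\begin{lemma}\label{lemma:initial}
We have $\bar Y_0\prec N^{-1}$ and $\|\cK_0^\circ-\Theta_0\|\prec N^{-9/8}$. For
a deterministic unit vector $\u$, each of $Y_0(\u)$, $N\|\KK[I,G_0-m]\|$, and
$N\|\LL[I,G_0-m]\|$ is $\O(N^{-1/2})$.
\end{lemma}
\begin{proof}
If $t=0$, then $G_0=m$. Otherwise, $m$ is the Stieltjes transform at $z_0(m)$ of
the semicircle law of variance $t$, and $|z_0(m)|\geq c$. Rigidity of the
eigenvalues of $W$ \cite{EYY} gives the first bound. The second follows from
$\|G_0-m\|\prec\sqrt t\leq N^{-1/8}$ and Lemma \ref{lemma:kernel}.

By invariance, we may write $G_0=\sum_ig_{\pi(i)}\u_i\u_i^*$, where the
eigenvalues $g_i\prec1$, the Haar basis $(\u_i)$, and the uniform permutation
$\pi$ are independent. The mean over $\pi$ is $\av{G_0}$. A transposition changes
$(G_0)_{\u\u}$, $N\KK[I,G_0]$, and $N\LL[I,G_0]$ by $\O(1/N)$. Reveal $\pi$ one
value at a time and apply Lemma \ref{lemma:azuma}.
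\end{proof}

\subsection{Linear functions of the resolvent}

Fix a small $\tau\leq\min(\eps,1)/20$ and a large $D$. Define the exceptional set
\[B_l=\Big\{\y:\sup_{m\in\DD_l}|Y_l(\y)|>N^{2\tau}\Psi_l\Big\}.\]
Let $T$ be the first $l\leq L$ at which one of the bounds
\begin{equation}\label{eq:stop}
\nu(B_l)\leq N^{-D},\qquad
\sup_{m\in\DD_l}\|\cK_l^\circ-\Theta_l\|\leq N^{-\tau}\Psi_l^2,\qquad
\sup_{m\in\DD_l}\|Y_l\|_2\leq N^\tau\Psi_l
\end{equation}
fails, with $T=\infty$ if there is none. This is a stopping time for the
filtration $\mathcal F_l$ generated by $W,\x_1,\ldots,\x_l$. Let $\Omega$ be the
event that $\x_{l+1}\notin B_l$ for all $l<\min(T,L)$. Then
$\P[\Omega^c]\leq nN^{-D}$.

Fix $j\leq L$ and $m\in\DD_j$. We show that on $\Omega\cap\{j\leq T\}$, all three
bounds hold at time $j$ with high probability. Every estimate at time $j$ below
is understood on this event. We apply Lemma \ref{lemma:azuma} to increments
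multiplied by $\mathbf 1\{l<T,\ \x_{l+1}\notin B_l\}$. Accordingly, $\E_l$
denotes integration in $\x=\x_{l+1}$ over the complement of $B_l$. Since
$\|G_l\|\leq CN$, the set $B_l$ contributes $O(N^{-20})$ to any integral or norm
below when $D$ is large, and we omit such terms.

Let $l<\min(j,T)$, and drop the subscript $l$. Set
$\tG=(H_l-z_{l+1}(m))^{-1}=G(1-bG/N)^{-1}$. By (\ref{eq:char}), (\ref{eq:stop}),
and the Ward identity, both $G$ and $\tG$ satisfy
\begin{equation}\label{eq:apriori}
|G|_\infty\leq C\omega,\qquad|G|_2\leq C\Psi,\qquad
\|G\y\|^2=\|G^*\y\|^2\leq CN\Psi^2\quad\text{for }\y\notin B.
\end{equation}
In particular, $\tG_{\y\y}=G_{\y\y}+O(\Psi^2)$ for $\y\notin B$. Define $h=0$ on
$B$ and
\[h(\y)=b-(1+\tG_{\y\y})^{-1}=b^2Y(\y)+O(N^{4\tau}\Psi^2)
\qquad\text{for }\y\notin B.\]
The Sherman--Morrison formula and isotropy give
\begin{equation}\label{eq:Delta}
\Delta:=G_{l+1}-G_l=\frac bNG\tG-\frac{\tG\x\x^*\tG}{1+\tG_{\x\x}},\qquad
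\E_l\Delta=\frac1N\tG V_h\tG-\frac{b^2}{N^2}\tG G\tG.
\end{equation}
As $\|V_h\|\prec\|h\|_2\leq CN^\tau\Psi$, we obtain
\begin{equation}\label{eq:Deltabound}
|\Delta|_1\leq C\Psi^2\quad\text{for }\x\notin B,\qquad
|\E_l\Delta|_1\prec N^\tau\Psi^3.
\end{equation}

Lemma \ref{lemma:kernel} bounds $N\|\KK[I,A]\|$ and $N\|\LL[I,A]\|$ by
$\O(|A|_1)$. So Lemmas \ref{lemma:azuma} and \ref{lemma:initial}, with
(\ref{eq:sums}) and (\ref{eq:Deltabound}), yield
\begin{equation}\label{eq:linearop}
N\|\KK[I,G_j-m]\|+N\|\LL[I,G_j-m]\|\prec N^\tau\Psi_j.
\end{equation}

Next, fix a unit vector $\u\in\C^N$, and stop the process also when
$|Y_l(\u)|>N^{2\tau}\Psi_l$. Before this time, the last bound of
(\ref{eq:apriori}) holds for $\u$. Then $\Delta_{\u\u}\prec\Psi^2$ by Assumption
\ref{assump:main}(c), and $\E_l\Delta_{\u\u}\prec N^\tau\Psi^3$ by
(\ref{eq:Delta}). Summing as above gives $Y_l(\u)\prec N^\tau\Psi_l$ up to and
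including the additional stopping time. So with high probability this stopping
does not occur, and
\begin{equation}\label{eq:pointwise}
Y_j(\u)\prec N^\tau\Psi_j.
\end{equation}
This is uniform in $\u$ and holds simultaneously over $m\in\DD_j$. By Fubini's
theorem and Markov's inequality, the first bound of (\ref{eq:stop}) holds at time
$j$ with high probability.

\subsection{Quadratic functions of the resolvent}

The kernel $\cK$ is symmetric, and its action on constants is
\[(\cK1)(\y)=\frac{(G^2)_{\y\y}}N=\frac{1+\partial_mY(\y)}{Nz_l'(m)}.\]
For $\y\notin B$, the analytic function $m\mapsto Y(\y)$ is bounded by
$N^{2\tau}\Psi$ on $\DD_l$, and by $CN$ on the disc of radius $2r_l$. By
Hadamard's three-circles theorem, it is $O(N^{2\tau}\Psi)$ up to radius
$(1+1/\log N)r_l$. Since $Nr_l|z_l'|\geq c/\omega$ by (\ref{eq:zprime}), Cauchy's
estimate gives
\begin{equation}\label{eq:K1}
(\cK1)(\y)=\frac1{Nz_l'(m)}+O(N^{3\tau}\omega\Psi)\qquad\text{for }\y\notin B.
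\end{equation}

We now consider $\cK^\circ$. By Lemma \ref{lemma:kernel} and
(\ref{eq:Deltabound}), the increment
\[\cK_{l+1}-\cK_l=\KK[G,\Delta]+\KK[\Delta,G]+\KK[\Delta,\Delta]\]
has operator norm $\O(\omega\Psi^2)$. This is smaller than the Hilbert--Schmidt
bound $\Psi^3$, and it is the gain on which the argument rests. By Lemma
\ref{lemma:azuma}, the martingale parts sum to
$\O(\omega_j\Psi_j)=\O(N^{-\eps}\Psi_j^2)$.

The first two terms have conditional mean $\O(N^\tau\omega\Psi^3)$. In the third,
the summand $bG\tG/N$ of $\Delta$ contributes $\O(\omega^2\Psi^2)$, because
$|G\tG/N|_\infty\leq C\omega^2$. What remains has conditional mean
\[\E_l\Big[\frac{\tG_{\y\x}\tG_{\x\y}\,\tG_{\x\y'}\tG_{\y'\x}}
{(1+\tG_{\x\x})^2}\Big]=\big(\tilde\cK(b-h)^2\tilde\cK\big)(\y,\y'),\qquad
\tilde\cK=\KK[\tG,\tG].\]
Here $\|\cK\|\prec\Psi^2$, $\|\tilde\cK-\cK\|\prec\omega\Psi^2$, and
$\|h\|_\infty\leq CN^{2\tau}\Psi$. So in operator norm,
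\[\E_l[\cK_{l+1}-\cK_l]=b^2\cK^2+\O(N^{2\tau-\eps}\Psi^4).\]
By (\ref{eq:K1}),
$(1-\Pi)\cK^2(1-\Pi)=(\cK^\circ)^2+O(N^{6\tau}\omega^2\Psi^2)$. Comparing with
(\ref{eq:Theta}), the errors $e_l=\|\cK_l^\circ-\Theta_l\|$ satisfy
\[e_j\leq e_0+\frac CN\sum_{l<j}e_l+C\sum_{l<j}e_l^2+\O(N^{2\tau-\eps}\Psi_j^2).\]
By (\ref{eq:stop}), $\sum_{l<j}e_l^2\leq CN^{-2\tau}\Psi_j^2$. Lemma
\ref{lemma:initial} and Gronwall's inequality give
$e_j\prec N^{-2\tau}\Psi_j^2$, which implies the second bound of
(\ref{eq:stop}).

\begin{proof}[Proof of Lemma \ref{lemma:linear}]
It remains to verify the third bound. We have $\|Y_{l+1}-Y_l\|_2\prec\Psi^2$.
Since $N^{-1}(\tG V_h\tG)_{\y\y}=(\tilde\cK h)(\y)$, equation (\ref{eq:Delta})
gives, in $L^2(\nu)$,
\begin{equation}\label{eq:drift}
\E_l[Y_{l+1}-Y_l]=b^2\cK Y+\O(N^{4\tau}\omega\Psi^2).
\end{equation}
By (\ref{eq:K1}), up to the same error $\cK Y$ has mean $\bar Y/(Nz_l')$ and
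centered part $\cK^\circ Y^\circ$. Hence
\[\|Y_j^\circ\|_2\leq C\sum_{l<j}\|\cK_l^\circ\|\,\|Y_l^\circ\|_2+\O(\Psi_j).\]
Now $\sum_{l<j}\|\cK_l^\circ\|\leq C+CN^{-\tau}\log N$ by (\ref{eq:Theta}) and
(\ref{eq:stop}). So Gronwall's inequality gives $\|Y_j^\circ\|_2\prec\Psi_j$.

For the mean, the increment is
\[\av\Delta=\frac bN\av{G\tG}-\frac{(\tilde\cK1)(\x)}{1+\tG_{\x\x}}.\]
For $\x\notin B$, we have $(\tilde\cK1)(\x)=(\cK1)(\x)+O(\omega\Psi^2)$. By
(\ref{eq:K1}), $\av\Delta$ is then within $O(N^{3\tau}\omega\Psi)$ of an
$\mathcal F_l$-measurable quantity. With (\ref{eq:drift}), this gives
\[\bar Y_{l+1}=\Big(1+\frac{b^2}{Nz_l'(m)}\Big)\bar Y_l+D_l
+\O(N^{4\tau}\omega_l\Psi_l^2)\]
for martingale differences $D_l\prec N^{3\tau}\omega_l\Psi_l$. The factor in
parentheses is deterministic, and by (\ref{eq:char}) its modulus is at most
$s_l(m)/s_{l+1}(m)$. An error at time $l$ is therefore amplified at time $j$ by
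at most $C\omega_j/\omega_l$. Lemmas \ref{lemma:azuma} and \ref{lemma:initial}
and (\ref{eq:sums}) yield
\begin{equation}\label{eq:mean}
\bar Y_j\prec N^{4\tau}\omega_j\leq\Psi_j.
\end{equation}

Thus all bounds in (\ref{eq:stop}) hold at time $j$, and a union bound over $j$
shows $\P[\Omega^c\cup\{T\leq L\}]\leq CN^{1-D}$. As $D$ is arbitrarily large and
$\tau$ is arbitrarily small, the lemma follows from (\ref{eq:linearop}),
(\ref{eq:pointwise}), and (\ref{eq:mean}) at $j=L$, together with polarization.
\end{proof}

\subsection{Fluctuation averaging}

The following argument is the fluctuation averaging of
\cite[Appendix B]{EKYYb} and \cite[Appendix A.1]{FJS}, with Lemma
\ref{lemma:linear} taking the place of (\ref{eq:QFC}).

\begin{proof}[Proof of Lemma \ref{lemma:FA}]
For a set $\cS$ of bounded size, let $G^{(\cS)}$ be the resolvent at
$z=z_l(m)$ with the samples in $\cS$ removed. As $z=z_{l-|\cS|}(m)+O(1/N)$, Lemma
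\ref{lemma:linear} and (\ref{eq:ward}) give $(G^{(\cS)}-m)_{\u\v}\prec\Psi$ and
$|G^{(\cS)}|_2\prec\Psi$. Let $\cQ_j$ be the operator that subtracts the
expectation over $\x_j$, and set $\cQ_\cS=\prod_{j\in\cS}\cQ_j$. Define
\[q_j=\x_j^*G^{(j)}\x_j,\qquad\zeta_j=\cQ_jq_j=q_j-\av{G^{(j)}}\prec\Psi.\]

We claim that $\cQ_\cS\zeta_j\prec\Psi^{|\cS|+1}$ for non-empty
$\cS\not\ni j$. For $i,i'\in\cS\cup\{j\}$, let
$\Gamma_{ii'}=\x_i^*G^{(\cS\cup\{j\})}\x_{i'}-m\mathbf 1\{i=i'\}\prec\Psi$. For
$\cT\subseteq\cS$, let $q_j^\cT$ be $q_j$ with the samples in $\cS\setminus\cT$
removed. By the Woodbury identity, with high probability
\[q_j^\cT=m+\Gamma_{jj}+\sum_{k\geq1}(-b)^k\sum_{i_1,\ldots,i_k\in\cT}
\Gamma_{ji_1}\Gamma_{i_1i_2}\cdots\Gamma_{i_kj}.\]
In $\sum_\cT(-1)^{|\cS\setminus\cT|}q_j^\cT$, only the terms that visit all of
$\cS$ survive, so this sum is $\O(\Psi^{|\cS|+1})$. Applying $\cQ_j\cQ_\cS$ to it
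gives $\cQ_\cS\zeta_j$, which proves the claim.

Expand $\E|\sum_j\zeta_j|^{2p}$, and consider a term in which exactly $k$ indices
occur once. For each of these indices $i$, insert $1=\cQ_i+(1-\cQ_i)$ before every
other factor. The expectation vanishes unless each such $\cQ_i$ is chosen at least
once, so the term is $\O(\Psi^{2p+k})$. There are $O(N^{p+k/2})$ such terms, and
$\Psi\geq N^{-1/2}$. By Markov's inequality, $N^{-1}\sum_j\zeta_j\prec\Psi^2$.

Finally, $q_j=\av G+\zeta_j+\O(\Psi^2)$ by the Sherman--Morrison formula, and
\[1+z\av G=\frac1N\sum_{j\leq l}\frac{q_j}{1+q_j}
=\frac lN\cdot\frac{\av G}{1+\av G}+\O(\Psi^2).\]
Dividing by $\av G$ gives $z_l(m)-z_l(\av G)\prec\Psi^2$. Since
$\av G-m\prec\Psi$, a Taylor expansion yields $z_l'(m)(\av G-m)\prec\Psi^2$, and
(\ref{eq:char}) completes the proof.
\end{proof}

\end{document}
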